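\documentclass[11pt,reqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\GW}{\mathbf{G}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\Inf}{\mathsf{I}}
\newcommand{\h}{\mathsf{h}}
\newcommand{\g}{\mathsf{g}}
\newcommand{\p}{\mathsf{p}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
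\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\eqdf}{\stackrel{\mathrm{def}}{=}}

\title{Gaussian Waves on Random Covering Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a uniformly random covering of degree $n$ of a closed orientable hyperbolic surface. We show that with probability tending to one, \emph{every} new Laplace eigenfunction of $X$ with eigenvalue in a fixed compact subset of $(\frac14,\infty)$ looks, around a random point, like a scalar multiple of the isotropic Gaussian wave on the hyperbolic plane. The same holds for approximate eigenfunctions. This is Berry's random wave prediction in the large volume regime, except that we do not determine the scalar, which lies in $[0,1]$. It is the analog for closed surfaces of the theorem of Backhausz and Szegedy on random regular graphs.
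\end{abstract}

\tableofcontents

\section{Introduction}

In 1977, Berry \cite{Berry} proposed that the eigenfunctions of a chaotic system should locally resemble a Gaussian superposition of plane waves. This goes far beyond quantum ergodicity, which concerns only quadratic statistics: it prescribes the entire local distribution of an individual eigenfunction. Abert, Bergeron and Le Masson \cite{ABL} recast the prediction in the language of Benjamini--Schramm convergence. They also considered a \emph{level aspect}, in which the eigenvalue stays bounded and the manifold grows.

The main evidence in the level aspect comes from graphs. Backhausz and Szegedy \cite{BS} proved that every non-trivial eigenvector, and even every almost eigenvector, of a random regular graph is locally close to a multiple of the Gaussian wave on the regular tree.

The purpose of this paper is to prove such a theorem for closed surfaces. Fix a closed orientable hyperbolic surface $\Sigma=\Gamma\backslash\HH$ of genus $g\ge2$, where
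\begin{equation}\label{eq:pres}
\Gamma=\left\langle a_1,b_1,\ldots,a_g,b_g\,\middle|\,[a_1,b_1]\cdots[a_g,b_g]\right\rangle\le G\eqdf\mathrm{PSL}_2(\R).
\end{equation}
Every $\phi\in\X_n\eqdf\mathrm{Hom}(\Gamma,S_n)$ defines a covering $X_\phi=\Gamma\backslash(\HH\times[n])$ of $\Sigma$. We give $\X_n$ the uniform measure. This is the model for whose study Magee and Puder developed core surfaces \cite{MPcore,MP}. Writing $\gamma j$ for $\phi(\gamma)(j)$, a function $\psi$ on $X_\phi$ is a family $(\psi_j)_{j\in[n]}$ of functions on $\HH$ with
\[
\psi_{\gamma j}(\gamma x)=\psi_j(x).
\]
It is \emph{new} if $\sum_j\psi_j=0$, that is, if it is orthogonal to all functions lifted from $\Sigma$. The norms $\|\psi\|_p$ are taken with respect to the normalized area measure of $X_\phi$.

\begin{defn}[Local law and Gaussian wave]
The \textbf{local law} $\mu_\psi$ of a continuous real function $\psi$ on $X_\phi$ is the distribution of $\psi_j\in C(\HH)$, where $j\in[n]$ is uniformly random.

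For $\lambda=\frac14+\rho^2$, the \textbf{Gaussian wave} $\GW_\lambda$ is the centered Gaussian random function on $\HH$ with covariance $\omega_\lambda(d(x,x'))$, where $\omega_\lambda(r)=P_{-1/2+\ii\rho}(\cosh r)$ is the spherical function.
\end{defn}

We equip $C(\HH)$ with locally uniform convergence, and fix a metric $\mathrm{dist}$ inducing the weak topology on its probability measures. An event holds a.a.s.\ if its probability tends to $1$ as $n\to\infty$.

\begin{thm}\label{thm:main}
Let $I\subset(\frac14,\infty)$ be compact and let $\varepsilon>0$. There is $\eta>0$ such that the following holds a.a.s. If $\psi$ is any new smooth real function on $X_\phi$ with $\|\psi\|_2=1$ and $\|\Delta\psi-\lambda\psi\|_2\le\eta$ for some $\lambda\in I$, then
\[
\mathrm{dist}\left(\mu_\psi,\ \mathrm{Law}(\sigma\GW_\lambda)\right)\le\varepsilon,\qquad\text{where}\quad\sigma=\sqrt{\pi/2}\,\|\psi\|_1 .
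\]
\end{thm}

In particular, the theorem covers all new eigenfunctions with eigenvalue in $I$ simultaneously. There is no averaging over the spectrum and no exceptional set of eigenfunctions.

\begin{rem}\label{rem:sigma}
We always have $\sigma\le1+o(1)$, and $1-\sigma^2$ is the part of the $L^2$-mass of $\psi$ carried by a set of vanishing relative area. For approximate eigenfunctions the factor $\sigma$ cannot be removed: the new part of a spherical function, cut off slowly inside a large embedded disc, has $\sigma=o(1)$. For true eigenfunctions one expects $\sigma\to1$. We do \emph{not} prove this, nor that $\sigma$ stays away from $0$. The theorem of \cite{BS} has the same limitation.
\end{rem}

Let $m_p$ denote the $L^p$-norm of a standard real Gaussian variable.

\begin{cor}\label{cor:main}
Fix $I$ as above, $1\le q<2<p<\infty$ and $\varepsilon,K>0$. A.a.s., every new real eigenfunction $\psi$ of $X_\phi$ with $\|\psi\|_2=1$ and eigenvalue $\lambda\in I$ satisfies the following.
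\begin{enumerate}
\item $\|\psi\|_q\le m_q+\varepsilon$ and $\|\psi\|_p\ge m_p-\varepsilon$.
\item If $\|\psi\|_p\le K$, then $\mathrm{dist}(\mu_\psi,\mathrm{Law}(\GW_\lambda))\le\varepsilon$.
\item If $\|\psi\|_1\ge\varepsilon$, then $\psi$ has at least $cn$ nodal domains, where $c=c(\Sigma,I)>0$.
\end{enumerate}
\end{cor}

Two features of graphs, on which the known arguments rest, are missing here.

\paragraph{Local switchings}
One can cut a few edges of a random graph and reconnect them at random. In a covering of a closed surface, this creates branch points. Moreover, the formulas of \cite{MP,MNP} for the probability of seeing a given tiled surface are effective only when that surface is much smaller than $n$, whereas an eigenfunction involves the whole covering.

\paragraph{Finite dimensional boundary data}
On a tree, the two sides of an edge communicate through two numbers, and \cite{BS} compares the differential entropies of a star and of an edge. The Cauchy data of an eigenfunction along a geodesic are infinite dimensional and determine it everywhere, so this comparison has no direct counterpart.

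\medskip

Our argument is of a different kind. We cut the covering along long geodesic segments of total length of order $\delta n$, and show that the cut surface can be reglued in nearly as many ways as if the segments could be matched freely. Suppose that someone who knows only the cut surface receives a very noisy description of $\psi$. With only $O(\delta n/t)$ bits, we can let them see $\psi+\sqrt t\,W$, where $W$ is a wave-like Gaussian noise and $t$ is a large constant. If $\psi$ is not Gaussian, a nonlinear filter removes this noise, however large $t$ is, and recovers a fixed feature of $\psi$. The filter needs to see only a half-plane, so it works on each side of a cut separately. Comparing the two sides reveals $c\,\delta n$ bits about the gluing, with $c>0$ independent of $t$. This is more than was sent.

\subsubsection*{Related works}

Quantum ergodicity in the level aspect is due to Le Masson and Sahlsten \cite{LS}, and was extended in \cite{ABL}. Upper bounds on $L^p$-norms of eigenfunctions of random surfaces were obtained in \cite{GLST}. For random regular graphs, He, Huang and Yau \cite{HHY} showed that the variance is $1$ at the edge of the spectrum. We are not aware of an earlier result identifying the local law of all eigenfunctions in a model of closed hyperbolic surfaces.

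Our proof depends on the strong convergence theorem of Magee, Puder and van Handel \cite{MPvH}. The principle that a structure carried by most coverings must obey entropy inequalities goes back, for free groups, to Bowen \cite{Bowen}, and is central in \cite{BS}, from which we also borrow the term ``typical''. The encoding of coverings in Section \ref{sec:cut} is inspired by the use of one-ended dual forests to prove treeability of planar groups \cite{CGMT}.

\subsubsection*{Notation}

The Laplacian $\Delta$ is non-negative. We fix a compact fundamental polygon $D$ for $\Gamma$ and a point $o\in D$, and write $|\gamma|=d(o,\gamma o)$ and $\Xi(r)=(1+r)e^{-r/2}$. The norm of $z\in\C[\Gamma]$ in the regular representation is $\|z\|_\red$. Shannon entropy and mutual information are denoted $\Ent$ and $\Inf$, and $\h(s)=-s\log s-(1-s)\log(1-s)$. For symmetric matrices, $C\preceq C'$ means that $C'-C$ is positive semidefinite. Implied constants may depend on $\Sigma$, $\lambda$ and the limit law under discussion. Other dependencies are shown by subscripts.

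\subsubsection*{Paper outline}

Section \ref{sec:typical} recalls what we need about random coverings and reduces Theorem \ref{thm:main} to a statement on their limits, the \emph{typical waves}. Section \ref{sec:tempered} studies the larger class of \emph{tempered waves} and constructs the filter. Section \ref{sec:cut} explains how to cut and reglue a covering. Section \ref{sec:proof} combines the two.

\section{Random coverings and typical waves}\label{sec:typical}

We use two theorems on random coverings. Let $\mathrm{std}$ be the representation of $S_n$ on functions on $[n]$ with sum zero.

\begin{thm}\label{thm:input}
Let $\phi\in\X_n$ be uniformly random.
\begin{enumerate}
\item \cite{MPvH} For every $z\in\C[\Gamma]$, $\|\mathrm{std}\circ\phi(z)\|\to\|z\|_\red$ in probability.
\item \cite[Thm.~1.2]{MP} For every $1\ne\gamma\in\Gamma$, the expected number of fixed points of $\phi(\gamma)$ is $O_\gamma(1)$.
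\end{enumerate}
\end{thm}

We also use Frobenius' formula: a permutation $s\in S_n$ is a product of $k\ge1$ commutators in exactly $n!^{2k-1}\sum_\chi\chi(s)/\chi(1)^{2k-1}$ ways, the sum being over irreducible characters. In particular,
\begin{equation}\label{eq:size}
|\X_n|\ge n!^{2g-1}.
\end{equation}

\begin{lem}
A.a.s., each of the permutations $\phi(a_1),\ldots,\phi(b_g)$ has at most $n^{2/3}$ cycles.
\end{lem}

\begin{proof}
The group $S_n$ has $e^{O(\sqrt n)}$ irreducible characters. By Frobenius' formula with $k=g-1$, given values of $\phi(a_i),\phi(b_i)$ extend to at most $n!^{2g-3}e^{O(\sqrt n)}$ elements of $\X_n$. So the law of each generator has density at most $e^{O(\sqrt n)}$ with respect to the uniform measure on $S_n$. Under the uniform measure $\E[2^{\#\mathrm{cycles}}]=n+1$, and Markov's inequality finishes the proof.
\end{proof}

By a diagonal argument there are conjugation invariant sets $\mathcal G_n\subseteq\X_n$, of probability tending to $1$, such that uniformly over $\phi\in\mathcal G_n$:
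\begin{itemize}
\item \textbf{G1:} $\|\mathrm{std}\circ\phi(z)\|\le\|z\|_\red+o(1)$ for every fixed $z\in\C[\Gamma]$.
\item \textbf{G2:} $\phi(\gamma)$ has $o(n)$ fixed points for every fixed $\gamma\ne1$.
\item \textbf{G3:} Every generator has at most $n^{2/3}$ cycles.
\end{itemize}

From now on $\lambda=\frac14+\rho^2$ with $\rho>0$. The group $\Gamma$ acts on $C(\HH)$ by $(\gamma f)(x)=f(\gamma^{-1}x)$, so that $\psi_{\gamma j}=\gamma\psi_j$. It acts on functions on $C(\HH)$ by $(\pi(\gamma)F)(f)=F(\gamma^{-1}f)$.

\begin{defn}[Tempered and typical waves]\label{def:waves}
A \emph{wave} is a $\Gamma$-invariant probability measure $\mu$ on $C(\HH)$, supported on real solutions of $\Delta f=\lambda f$, such that $\E_\mu\int_Df^2\le\mathrm{area}(D)$ and $\E_\mu f(x)=0$ for all $x$. It is \emph{tempered} if $\|\pi(z)\|\le\|z\|_\red$ for all $z\in\C[\Gamma]$, on the space $L^2_0(\mu)$ of functions of mean zero.

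A probability measure $\mu$ on $C(\HH)$ is \emph{typical} if, along some sequence $n\to\infty$, there are sets $\mathcal B_n\subseteq\mathcal G_n$ with $|\mathcal B_n|\ge e^{-o(n)}|\X_n|$, and for each $\phi\in\mathcal B_n$ a new smooth real function $\psi$ on $X_\phi$ with $\|\psi\|_2=1$, such that $\|\Delta\psi-\lambda\psi\|_2\to0$ and $\mu_\psi\to\mu$ uniformly over $\mathcal B_n$.
\end{defn}

When $\|\psi\|_2$ and $\|\Delta\psi\|_2$ are bounded, elliptic regularity bounds $\frac1n\sum_j\|\psi_j\|^2_{H^2(B)}$ for every ball $B$. As $H^2(B)$ embeds compactly in $C(\overline B)$, the laws $\mu_\psi$ lie in a fixed compact set, and the variables $\psi_j(x)$ have second moments bounded uniformly in $x$.

\begin{lem}\label{lem:typ-temp}
A typical measure is a tempered wave.
\end{lem}

\begin{proof}
Invariance and the weak form of the equation $\Delta f=\lambda f$ pass to the limit. The second moment bound follows from Fatou's lemma, and the vanishing of the mean from newness and uniform integrability. If $F$ is bounded and continuous on $C(\HH)$, apply \textbf{G1} to the vector $(F(\psi_j))_j$ minus its average. In the limit we get $\|\pi(z)(F-\E_\mu F)\|\le\|z\|_\red\|F-\E_\mu F\|$. Such functions $F$ are dense in $L^2(\mu)$.
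\end{proof}

The rest of the paper proves the following.

\begin{thm}\label{thm:typical}
Every typical wave is the law of $\sigma\GW_\lambda$ for some $\sigma\in[0,1]$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main} given Theorem \ref{thm:typical}]
Suppose the theorem fails for $I$ and $\varepsilon$. Then for every $k$ there is $p_k>0$ such that for infinitely many $n$, with probability at least $p_k$, $\phi$ lies in $\mathcal G_n$ and carries a counterexample $(\psi,\lambda_\psi)$ with $\eta=1/k$. The pairs $(\mu_\psi,\lambda_\psi)$ lie in a compact metric space, which we cover by $N_k$ balls of radius $1/k$. Choose such an $n=n_k>n_{k-1}$ with $\log(N_k/p_k)\le n_k/k$, and a ball which accounts for probability at least $p_k/N_k$. Along a subsequence, the centers of these balls converge to a pair $(\mu,\lambda)$, and $\mu$ is typical. So $\mu=\mathrm{Law}(\sigma\GW_\lambda)$. By uniform integrability $\|\psi\|_1\to\sigma\sqrt{2/\pi}$. Since $\mathrm{Law}(\sigma\GW_\lambda)$ is continuous in $(\sigma,\lambda)$, these functions are not counterexamples for large $k$.
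\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
By Theorem \ref{thm:main} and compactness, it is enough to consider a sequence of eigenfunctions with $\mu_\psi\to\mathrm{Law}(\sigma\GW_\lambda)$, where $\sigma\le1$. Uniform integrability gives $\|\psi\|_q\to\sigma m_q$. If $\|\psi\|_p$ is bounded, then $\psi^2$ is uniformly integrable, so $\sigma=1$, and $\liminf\|\psi\|_p\ge m_p$ by Fatou's lemma. This proves (1) and (2).

In (3) we have $\sigma>0$. Choose $r$ with $\omega_\lambda(r)<0$. The event that $f(o)>0$ while $f<0$ on the circle of radius $r$ about $o$ is open and scale invariant. It has positive probability for $\GW_\lambda$, because $\GW_\lambda-\GW_\lambda(o)\,\omega_\lambda(d(o,\cdot))$ is independent of $\GW_\lambda(o)$. By compactness, both $r$ and this probability may be controlled uniformly on $I$. Each $j$ for which $\psi_j$ lies in the event gives a nodal domain that contains the point $[o,j]$ and lies within distance $r$ of it. Each domain arises from boundedly many $j$.
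\end{proof}

\section{Tempered waves}\label{sec:tempered}

Throughout this section $\mu$ is a tempered wave and $\cH=L^2_0(\mu)$, with complex scalars. Let $\cK\cong L^2(D)\otimes\cH$ be the Hilbert space of maps $V\colon\HH\to\cH$ that satisfy $V(\gamma x)=\pi(\gamma)V(x)$ and are square integrable on $D$. The Laplacian is self-adjoint on $\cK$. The evaluation map $\Psi(x)(f)=f(x)$ is a smooth element of $\cK$, and $\Delta\Psi=\lambda\Psi$.

\subsection{The covariance}

By a \emph{kernel} we mean a continuous $\Gamma$-invariant function $k$ on $\HH\times\HH$, supported within a bounded distance of the diagonal. It acts on $\cK$ as a finite sum $\sum_\gamma k_\gamma\otimes\pi(\gamma)$, and on $L^2(\HH)$ as the same sum with the regular representation in place of $\pi$. Since $\pi$ extends to the reduced $C^*$-algebra,
\begin{equation}\label{eq:transfer}
\|k\|_{\cK\to\cK}\le\|k\|_{L^2(\HH)\to L^2(\HH)}.
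\end{equation}
The Selberg transform of a non-zero, non-negative radial kernel exceeds its norm on $L^2(\HH)$ at every eigenvalue in $[0,\frac14)$. Hence
\begin{equation}\label{eq:L}
L\eqdf\Delta-\tfrac14\ge0\quad\text{on }\cK .
\end{equation}

\begin{prop}[Isotropy]\label{prop:cov}
There is $\sigma\in[0,1]$ with $\E_\mu[f(x)f(x')]=\sigma^2\omega_\lambda(d(x,x'))$.
\end{prop}

\begin{proof}
Denote the covariance by $B$, and let $\overline B(x,x')$ be the mean of $B(hx,hx')$ over $h\in\Gamma\backslash G$. It suffices to show that $B=\overline B$, for then $B$ is a radial eigenfunction and $\sigma\le1$ by Definition \ref{def:waves}. Let $k=(B-\overline B)\cdot\chi(d(\cdot,\cdot))$, where $\chi\ge0$ is continuous with compact support. Then $k(hx,hx')$ has mean zero over $\Gamma\backslash G$, and
\[
\langle k\Psi,\Psi\rangle=\int_D\int_\HH kB=\int_D\int_\HH\chi\cdot(B-\overline B)^2 .
\]
We show that this vanishes.

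Let $\beta\ge0$ be even, with $\beta(0)=1$ and $\widehat\beta\in C_c^\infty(\R)$. The function $\beta(\frac{\nu-\rho}{\eta})+\beta(\frac{\nu+\rho}{\eta})$ of the spectral parameter $\nu$ is the Selberg transform of a radial kernel $P_\eta$. It multiplies $\Psi$ by a number which is at least $1$. By \eqref{eq:transfer}, it is enough to prove that $\|P_\eta kP_\eta\|\to0$ on $L^2(\HH)$ as $\eta\to0$. So let $u,u'\in L^2(\HH)$ be images of unit vectors under $P_\eta$. They have norm $O(1)$, and their images under $\Delta-\lambda$ have norm $O(\eta)$.

We use a commutator identity of Rellich--Morawetz type. In upper half-plane coordinates $x+\ii y$, the operator $\mathcal A=y\partial_y-\frac12$ is skew-symmetric, and
\begin{equation}\label{eq:laplace}
\Delta=\tfrac14-\mathcal A^2-y^2\partial_x^2,\qquad[\mathcal A,\Delta]=-2y^2\partial_x^2 .
\end{equation}
Therefore $\|y\partial_xu\|^2=-\mathrm{Re}\langle(\Delta-\lambda)u,\mathcal Au\rangle=O(\eta)$, and likewise for $u'$. (The identity extends from $C_c^\infty$ to the domain of $\Delta$.)

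Let $s$ range over the maps $w\mapsto yw+x$, with the measure $ds=dx\,dy/y^2$. Then
\[
\langle ku,u'\rangle=\int_\HH\int k(s\ii,sw)\,u(sw)\,\overline{u'(s\ii)}\,ds\,dw ,
\]
and only $w$ in a compact set contribute. Put $n_r(w)=w+r$. The substitution $s\mapsto sn_r$ preserves $ds$, and changes $u(sw)$ and $u'(s\ii)$ by $O_k(|r|\sqrt\eta)$ in $L^2(ds)$. Averaging over $r\in[0,R]$ gives
\[
|\langle ku,u'\rangle|\le O_k(1)\cdot\sup_{s,w}\left|\frac1R\int_0^Rk(sn_r\ii,sn_rw)\,dr\right|+O_k(R\sqrt\eta).
\]
The horocycle flow on $\Gamma\backslash G$ is uniquely ergodic \cite{Fur}, so the supremum tends to $0$ as $R\to\infty$. Let $\eta\to0$ and then $R\to\infty$.
\end{proof}

\subsection{Features that are visible from every half-plane}

For the rest of Section \ref{sec:tempered}, \emph{assume that $\mu$ is not Gaussian}. For a finitely supported $\theta\colon\HH\to\R$, put
\begin{equation}\label{eq:v}
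\ell(f)=\sum_x\theta(x)f(x),\qquad\kappa=\E_\mu e^{\ii\ell},\qquad v=e^{\ii\ell}-\kappa-\ii\kappa\ell\in\cH .
\end{equation}
The condition $\E_\mu[v\ell]=0$ is Stein's identity. If it held for all $\theta$, then each characteristic function $\varphi(s)=\E_\mu e^{\ii s\ell}$ would satisfy $\varphi'(s)=-s\varphi(s)\E_\mu\ell^2$, and $\mu$ would be Gaussian. So we may fix $\theta$ such that $\langle v,\Psi(x)\rangle\ne0$ for some $x$.

For $\beta\in C_c^\infty(\HH)$ define a smooth element of $\cK$ by
\[
V(x)=\sum_{\gamma}\beta(\gamma^{-1}x)\,\pi(\gamma)v .
\]
We have $\langle V,\Psi\rangle=\int_\HH\beta(x)\langle v,\Psi(x)\rangle\,dx$, and we choose $\beta$ so that this is non-zero. Replacing $\beta$ by $(\Delta-\frac14)\beta$ multiplies it by $\rho^2$, so we may also assume that $V\perp\ker L$. Let $Y$ be the orthogonal projection of $V$ to $\ker(\Delta-\lambda)$. Then $Y$ is smooth and $Y\ne0$.

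\begin{lem}\label{lem:halfplane}
Let $A\subset\HH$ be a half-plane, and let $\Gamma_A=\{\gamma:\gamma\,\mathrm{supp}\,\theta\subset A\}$. For all $x_0\in\HH$ and $\varepsilon>0$ there is a finitely supported $c\colon\Gamma_A\to\C$ with
\[
\|c\|_{\ell^2}\le\varepsilon\qquad\text{and}\qquad\Big\|\sum_\gamma c_\gamma\pi(\gamma)v-Y(x_0)\Big\|\le\varepsilon .
\]
\end{lem}

\begin{proof}
Otherwise $(0,Y(x_0))$ is outside the closure of the subspace $\{(c,\sum c_\gamma\pi(\gamma)v)\}$ of $\ell^2(\Gamma_A)\oplus\cH$. Then there is $w\in\cH$ such that $\gamma\mapsto\langle\pi(\gamma)v,w\rangle$ is in $\ell^2(\Gamma_A)$ and $\langle Y(x_0),w\rangle\ne0$. It follows that $\langle V(\cdot),w\rangle$ is square integrable on a smaller half-plane. Choose upper half-plane coordinates in which the latter contains $(-1,1)\times(0,1]$. We show that $\langle Y(\cdot),w\rangle\equiv0$, which is a contradiction.

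For smooth $U\in\cK$, $\chi\in C_c^\infty(-1,1)$ and $r\ge0$, let
\[
J_r(U,\chi)=e^{r/2}\int\chi(x)\,\langle U(x+\ii e^{-r}),w\rangle\,dx .
\]
By equivariance and local elliptic estimates, $\langle U(\cdot),w\rangle$ and its gradient are bounded on $\HH$ by a constant times $\|(1+\Delta)^2U\|$. So $J_r(U,\chi)$ and its $r$-derivative $J'_r(U,\chi)$ are
\begin{equation}\label{eq:Jbound}
O_w\big(e^{r/2}\,\|\chi\|_{L^1}\,\|(1+\Delta)^2U\|\big).
\end{equation}
By \eqref{eq:laplace},
\begin{equation}\label{eq:ode}
J_r''(U,\chi)+J_r(LU,\chi)=-e^{-2r}J_r(U,\chi'').
\end{equation}
Let $M_R$ denote either of the two averages $\frac1R\int_0^Re^{\pm\ii\rho r}(\cdot)\,dr$. By Cauchy--Schwarz, $r\mapsto J_r(V,\chi)$ is in $L^2(0,\infty)$, so $M_RJ_r(V,\chi)\to0$ as $R\to\infty$.

We claim that the same holds for $V_1=V-Y$. By \eqref{eq:L} we may put $C_r=\cos(r\sqrt L)$ and $S_r=\sin(r\sqrt L)/\sqrt L$. Differentiate $J_s'(S_{r-s}V_1,\chi)+J_s(C_{r-s}V_1,\chi)$ in $s$, use \eqref{eq:ode}, and integrate over $[0,r]$. This gives
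\[
J_r(V_1,\chi)=J_0'(S_rV_1,\chi)+J_0(C_rV_1,\chi)-\int_0^re^{-2s}J_s(S_{r-s}V_1,\chi'')\,ds .
\]
Applying $M_R$ replaces $C_r$ and $S_{r-s}$ by the following functions of $\nu=\sqrt L$:
\[
\frac1R\int_0^Re^{\pm\ii\rho r}\cos(r\nu)\,dr,\qquad\frac1R\int_s^Re^{\pm\ii\rho r}\,\frac{\sin((r-s)\nu)}{\nu}\,dr\qquad(0\le s\le R).
\]
The first is bounded by $1$, and the second by $2/\rho$, after one integration by parts. Both tend to $0$ for $\nu\notin\{0,\rho\}$. The spectral measure of $V_1$ has no atom at $\nu=0$ or $\nu=\rho$. The claim now follows from \eqref{eq:Jbound} and dominated convergence.

Thus $M_RJ_r(Y,\chi)\to0$ for both signs and all $\chi$. As $LY=\rho^2Y$, solving \eqref{eq:ode} gives
\[
J_r(Y,\chi)=\alpha_+e^{\ii\rho r}+\alpha_-e^{-\ii\rho r}-\int_r^\infty\frac{\sin(\rho(s-r))}{\rho}\,e^{-2s}J_s(Y,\chi'')\,ds ,
\]
and we conclude that $\alpha_+=\alpha_-=0$.

What remains is unique continuation from infinity (compare \cite{Maz}). We have shown that $|J_r(Y,\chi)|\le\int_r^\infty(s-r)e^{-2s}|J_s(Y,\chi'')|\,ds$. Iterating $k$ times, starting from \eqref{eq:Jbound}, yields
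\[
|J_r(Y,\chi)|\le C\,\|\chi^{(2k)}\|_{L^1}\,e^{(1/2-2k)r}/k!^2 ,
\]
with $C$ independent of $k$, $r$ and $\chi$. Given $\chi\in C_c^\infty(-\frac12,\frac12)$, let $\chi_k$ be its convolution with $2k$ copies of the uniform density on $[-\frac1{4k},\frac1{4k}]$. Then $\chi_k\in C_c^\infty(-1,1)$, $\chi_k\to\chi$ uniformly, and $\|\chi_k^{(2k)}\|_{L^1}\le(4k)^{2k}\|\chi\|_{L^1}$. Letting $k\to\infty$ shows that $J_r(Y,\chi)=0$ whenever $e^r>4e$. So the real analytic function $\langle Y(\cdot),w\rangle$ vanishes on an open set, and hence everywhere.
\end{proof}

\subsection{Removing the noise}

The linear term in \eqref{eq:v} was chosen so that, on average, $v$ does not respond to first order when noise is added to $f$. This is what makes the sums of Lemma \ref{lem:halfplane} robust. Call a matrix $C$, indexed by a finite set $\cX\subset\HH$, \emph{$K$-bounded} if it is real, positive semidefinite, and $|C(x,x')|\le K\,\Xi(d(x,x'))$.

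\begin{prop}[The filter]\label{prop:filter}
Let $\mu$ be a tempered wave which is not Gaussian. There is a real function $0\ne y\in L^2_0(\mu)$ with the following property. For every $\gamma_0\in\Gamma$, half-plane $A$ and $K,\varepsilon>0$, there exist
\begin{itemize}
\item a finite set $\cX\subset A$,
\item a continuous $F\colon C(\HH)\to\R$ with $\|F-\pi(\gamma_0)y\|_{L^2(\mu)}\le\varepsilon$, and
\item uniformly Lipschitz functions $F_C\colon\R^\cX\to\R$, one for each $K$-bounded matrix $C$,
\end{itemize}
such that for every $K$-bounded $\overline C$ there is a bounded continuous $\Theta\ge0$ on $C(\HH)$ with $\E_\mu\Theta\le\varepsilon^2$ and
\[
\E\,\big|F_C(f|_\cX+W)-F(f)\big|^2\le\Theta(f)\qquad\text{for all }f\in C(\HH),
\]
whenever $W\in\R^\cX$ is centered Gaussian with a $K$-bounded covariance $C\preceq\overline C$.
\end{prop}

\begin{proof}
After multiplying $\beta$ by a scalar, we may fix $x_0$ with $y\eqdf\mathrm{Re}\,Y(x_0)\ne0$. Apply Lemma \ref{lem:halfplane} at $\gamma_0x_0$, with an accuracy $\varepsilon'\le\varepsilon$ chosen below. Let $F=\mathrm{Re}\sum c_\gamma\pi(\gamma)v$, and let $\cX$ be the union of the sets $\gamma\,\mathrm{supp}\,\theta$ with $c_\gamma\ne0$.

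Write $\ell_\gamma=\pi(\gamma)\ell$ and $w_\gamma=\ell_\gamma(W)$. Let $Q_{\gamma\gamma'}=\E[w_\gamma w_{\gamma'}]$, and define $\overline Q$ from $\overline C$ in the same way. Then $Q\preceq\overline Q$, and the entries of both are $O_K(\Xi(|\gamma^{-1}\gamma'|))$. Define
\[
F_C(z)=\mathrm{Re}\sum_\gamma c_\gamma\left(e^{\ii\ell_\gamma(z)+Q_{\gamma\gamma}/2}-\kappa-\ii\kappa\,\ell_\gamma(z)\right).
\]
Put $e_\gamma=e^{\ii\ell_\gamma(f)}$ and $R_\gamma=e^{\ii w_\gamma+Q_{\gamma\gamma}/2}-1-\ii w_\gamma$. Then
\[
F_C(f|_\cX+W)-F(f)=\mathrm{Re}\sum_\gamma c_\gamma\big(e_\gamma R_\gamma+\ii(e_\gamma-\kappa)w_\gamma\big).
\]
A Gaussian computation gives $\E[R_\gamma w_{\gamma'}]=0$ and $\E[R_\gamma\overline{R_{\gamma'}}]=e^{Q_{\gamma\gamma'}}-1-Q_{\gamma\gamma'}$. So for some constant $K'$ depending on $K$ but not on $c$, the mean square error is at most
\[
\Theta(f)\eqdf K'\sum_{\gamma,\gamma'}|c_\gamma c_{\gamma'}|\,\Xi(|\gamma^{-1}\gamma'|)^2+\sum_{\gamma,\gamma'}c_\gamma(e_\gamma-\kappa)\,\overline{c_{\gamma'}(e_{\gamma'}-\kappa)}\ \overline Q_{\gamma\gamma'} .
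\]
Let $\alpha(\gamma)=\langle\pi(\gamma)v_0,v_0\rangle$, where $v_0=e^{\ii\ell}-\kappa\in\cH$. Then
\[
\E_\mu\Theta\le O_K(1)\sum_{\gamma,\gamma'}|c_\gamma c_{\gamma'}|\,\Omega(\gamma^{-1}\gamma'),\qquad\Omega(\gamma)\eqdf\Xi(|\gamma|)\big(\Xi(|\gamma|)+|\alpha(\gamma)|\big).
\]
It remains to see that convolution with $\Omega$ is bounded on $\ell^2(\Gamma)$. Then $\E_\mu\Theta=O_K(\varepsilon'^2)$, and we can take $\varepsilon'$ small.

The group $\Gamma$ has the rapid decay property \cite{Jol}: there is $m$ such that $\|z\|_\red=O(r^m\|z\|_{\ell^2})$ for $z$ supported on $B_r=\{|\gamma|\le r\}$, $r\ge1$. Since $\mu$ is tempered,
\[
\|\alpha\mathbf 1_{B_r}\|_{\ell^2}^2=\langle\pi(\overline\alpha\mathbf 1_{B_r})v_0,v_0\rangle=O\big(r^m\|\alpha\mathbf 1_{B_r}\|_{\ell^2}\big).
\]
So the $\ell^2$-norm of $\alpha$ on $B_r$ grows at most polynomially. The same holds for $\Xi(|\cdot|)$, as $|B_r|=O(e^r)$. Hence the restriction of $\Omega$ to $B_{r+1}\setminus B_r$ has $\ell^2$-norm, and therefore reduced norm, at most a polynomial in $r$ times $e^{-r/2}$. This is summable in $r$.
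\end{proof}

\section{Cutting and regluing a covering}\label{sec:cut}

In this section and the next, $\mu$ is a typical wave and $n$ runs along the sequence of Definition \ref{def:waves}. Choose $\phi\in\mathcal B_n$ uniformly, together with its function $\psi$, and then relabel $[n]$ by an independent uniform permutation. By \eqref{eq:size}, the resulting random pair $(\phi,\psi)$ satisfies
\begin{equation}\label{eq:entropy}
\Ent(\phi)\ge(2g-1)\log n!-o(n).
\end{equation}
We use the same letter for an element of $\Gamma$ and its image under $\phi$. A \emph{labeling} is a map $\xi\colon[n]\to\{0,1\}$ which is a function of $(\phi,\psi)$.

\begin{lem}\label{lem:handles}
Every labeling satisfies $\Ent(\xi)\le\Ent(\xi\mid b_1)+\Ent(\xi\mid b_2)+o(n)$.
\end{lem}

\begin{proof}
The generators other than $a_1$ determine $a_1b_1a_1^{-1}$. Then $a_1$ is determined by its value at one point of each cycle of $b_1$. By \textbf{G3}, $\Ent(\phi)\le\Ent(b_1,b_2)+(2g-3)\log n!+o(n)$. So \eqref{eq:entropy} gives $\Inf(b_1;b_2)=o(n)$. Finally, $\Ent(\xi)-\Ent(\xi\mid b_1)=\Inf(\xi;b_1)\le\Inf(b_2;b_1)+\Ent(\xi\mid b_2)$.
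\end{proof}

\subsection{Trunks, branches and cavities}

Let $(a,b)$ be one of the pairs $(a_1,b_1)$, $(a_2,b_2)$. Rotating the relator in \eqref{eq:pres}, we write it as $aba^{-1}b^{-1}u$, where $u$ is a word in the other generators. Thus
\begin{equation}\label{eq:rel}
aba^{-1}=u^{-1}b,\qquad\text{or equivalently}\qquad ba=uab .
\end{equation}
Fix $0<\tau<\delta<\frac14$. We write $o_*(1)$ for a quantity which tends to $0$ when first $n\to\infty$ (in the sense of $\limsup$) and then $\tau\to0$, all other parameters being fixed. We put $o_*(n)=n\cdot o_*(1)$. Given $\phi$, all random choices below are independent of each other and of $\psi$.

In each cycle of $a$, of length $l$ say, choose a uniformly random arc of $\lfloor\tau l\rfloor$ consecutive points. The union $T$ of these arcs is the \textbf{\emph{trunk}}. Let $U$ consist of $T\cup a^{-1}T$ and the least element of each cycle of $b$. By \textbf{G3},
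\begin{equation}\label{eq:TU}
|T|=\tau n+O(n^{2/3}),\qquad|U\setminus T|\le2n^{2/3},\qquad T\subseteq U\cap aU .
\end{equation}
Cut the cycles of $b$ immediately after each point of $U$, and call the resulting segments \textbf{\emph{branches}}. Cut the cycles of $u^{-1}b$ immediately after each point of $aU$, and call the segments \textbf{\emph{cobranches}}. By \eqref{eq:rel}, $a$ maps every branch onto a cobranch, preserving the order. Now \emph{select} each branch independently with probability $\delta$. Let $k$ be the number of selected branches and $S\subseteq[n]$ their union.

\begin{defn}[Cavity]
The \textbf{cavity} $\cC$ consists of the generators other than $a$ and $b$, the five sets $T$, $U$, $aU$, $U\cap S$ and $a(U\cap S)$, and the restrictions $b|_{[n]\setminus T}$ and $a|_{U\setminus S}$.
\end{defn}

By the next lemma, the cavity describes the tiled surface, in the sense of \cite{MPcore}, obtained from $X_\phi$ by removing the $b$-edges leaving $T$, the $a$-edges leaving $S$, and the faces adjacent to them. We call these edges \emph{hidden}.

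\begin{lem}\label{lem:cavity}
\begin{enumerate}
\item The cavity determines the branches, the cobranches, the sets $S$, $aS$ and $bT$, and the map $a|_{[n]\setminus S}$. Together with the matching of the $k$ selected branches to their cobranches, it determines $\phi$.
\item $\Ent(\phi\mid\cC)\ge\E\log k!-o_*(n)$.
\end{enumerate}
\end{lem}

\begin{proof}
Both $b$ and $u^{-1}b$ are known outside $T$, and $T\subseteq U\cap aU$. This determines the branches and cobranches. On a branch, $a$ is determined by its value at the last point, which lies in $U$. Once all of $a$ is known, the identity $b(aj)=uab(j)$ recovers $b$ along each cycle of $a$, starting from a point outside $T$. This proves (1).

The five sets have size at most $2\tau n$, so their joint entropy is at most $5\h(2\tau)n$. Given these sets, the number of possible cavities is at most
\[
n!^{2g-2}\cdot\frac{n!}{|T|!}\cdot(|U|-k)!\ \le\ \frac{n!^{2g-1}}{k!}\cdot\frac{|U|!}{|T|!}\ =\ \frac{n!^{2g-1}}{k!}\,e^{o(n)},
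\]
by \eqref{eq:TU}. Now use $\Ent(\phi\mid\cC)\ge\Ent(\phi)-\Ent(\cC)$ and \eqref{eq:entropy}.
\end{proof}

\begin{lem}\label{lem:long}
There is $M=M(\tau)$ such that for large $n$, at most $\tau n$ points lie in branches of length greater than $M$.
\end{lem}

\begin{proof}
Let $Q_a=\frac1m\sum_{i<m}a^{-i}$ and define $Q_b$ likewise. The group $\langle a,b\rangle$ is free on $a,b$. In its regular representation, let $E$ be the projection onto the reduced words not beginning with $b^{\pm1}$. The translates of this set of words by powers of $b$ are disjoint, and so are the translates of its complement by powers of $a$. Hence $\|Q_bQ_a\|_\red\le\|Q_bE\|+\|(1-E)Q_a\|\le2m^{-1/2}$.

Let $f=\mathbf 1_T-|T|/n$, and use the normalized norm on $[n]$. As $T$ consists of at most $n^{2/3}$ arcs, $\|Q_af-f\|=o(1)$. So $\|Q_bf\|^2\le4/m+o(1)$ by \textbf{G1}. On the other hand, $Q_bf(j)=-|T|/n$ whenever $j,bj,\ldots,b^{m-1}j\notin T$, and this holds for at least half the points of every branch longer than $2m$. The proportion of points in such branches is thus at most $8/(m\tau^2)+o(1)$. Take $m$ large and $M=2m$.
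\end{proof}

The next lemma says that locally, the cut is a sparse Bernoulli family of lifts of the closed geodesic of $b$.

\begin{lem}[Local picture]\label{lem:local}
Let $\cF\subset\Gamma$ be finite and $j\in[n]$ uniformly random. With probability $1-o_*(1)$, the points $\gamma j$ with $\gamma\in\cF$ are distinct and lie outside $U$, and $\gamma j$, $\gamma'j$ share a branch if and only if $\langle b\rangle\gamma=\langle b\rangle\gamma'$.
\end{lem}

\begin{proof}
Each $\gamma j$ is uniformly distributed. By \eqref{eq:TU} and Lemma \ref{lem:long}, with probability $1-O_\cF(\tau)$ all these points lie in branches of length at most $M$, and $U$ misses them as well as the $b$-segments joining those that come from a common coset. If two points from different cosets then share a branch, $j$ is fixed by one of the non-trivial elements $\gamma'^{-1}b^i\gamma$ with $|i|\le M$. By \textbf{G2}, this and any coincidence $\gamma j=\gamma'j$ have probability $o(1)$.
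\end{proof}

\subsection{Labels on the two sides of a cut}

Given a labeling $\xi$, let $\xi^-=\xi|_S$ and $\xi^+=\xi\circ a^{-1}|_{aS}$. These are the same labels, written on the two sides of the cut.

\begin{prop}\label{prop:gain}
Every labeling satisfies $\Inf(\phi;\xi^-,\xi^+\mid\cC)\ge\delta\,\Ent(\xi\mid b)-o_*(n)$.
\end{prop}

\begin{proof}
The \emph{type} of a branch of length at most $M$ is the word that $\xi$ spells along it. All longer branches have one additional type. Let $m_w$ be the number of branches of type $w$, and $k_w$ the number of selected ones.

Given $b$ and $U$, the labeling is determined by the types of the branches and the labels on the long branches. The number of types is bounded in terms of $\tau$, so by Lemma \ref{lem:long},
\[
\Ent(\xi\mid b)\le\E\log\frac{|U|!}{\prod_wm_w!}+o_*(n).
\]
With probability tending to $1$, $k_w=\delta m_w+o(n)$ for all $w$. Stirling's formula then gives
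\[
\E\log\frac{k!}{\prod_wk_w!}=\delta\,\E\log\frac{|U|!}{\prod_wm_w!}+o(n)\ge\delta\,\Ent(\xi\mid b)-o_*(n).
\]
From $(\cC,\xi^-,\xi^+)$ we can read the types of the selected branches and of the cobranches in $aS$, and the matching preserves types. By Lemma \ref{lem:cavity}(1), $\Ent(\phi\mid\cC,\xi^-,\xi^+)\le\E\log\prod_wk_w!$. Subtract this from Lemma \ref{lem:cavity}(2).
\end{proof}

\section{Typical waves are Gaussian}\label{sec:proof}

\subsection{A short message}

Sample $\phi'$ from the conditional law of $\phi$ given $\cC$, independently of everything else. Then $(\phi',\cC)$ has the same law as $(\phi,\cC)$. The Schreier graphs of $\phi$ and $\phi'$ differ only in hidden edges, whose endpoints form the set $\mathcal D=T\cup bT\cup S\cup aS$. In particular, the distance to $\mathcal D$ is the same in both graphs.

Fix $\vartheta\in C_c^\infty(\HH)$ with $\sum_\gamma\vartheta(\gamma x)=1$, and transplant $\psi$ to $X_{\phi'}$ by
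\begin{equation}\label{eq:transplant}
\widetilde\psi_j(x)=\sum_\gamma\vartheta(\gamma x)\,\psi_{\phi'(\gamma)j}(\gamma x),\qquad q\eqdf(\Delta-\lambda)\widetilde\psi .
\end{equation}
Note that $\widetilde\psi_j(x)=\psi_j(x)$ if $\phi'(\gamma)j=\phi(\gamma)j$ for all $\gamma$ with $\gamma x\in\mathrm{supp}\,\vartheta$. Let $r_0$ bound the word length of those $\gamma$ for which $\gamma D$ meets $\mathrm{supp}\,\vartheta$. Let $\cN\subseteq X_{\phi'}$ be the union of the tiles $D\times\{j\}$ with $j$ within distance $r_0$ of $\mathcal D$. On all other tiles, $\widetilde\psi=\psi$. We claim that, with respect to hyperbolic area,
\begin{equation}\label{eq:energy}
\int\widetilde\psi^2=O(n),\qquad\int_{\cN^c}q^2=o(n),\qquad\E\int_\cN q^2=O(\delta n).
\end{equation}
The first two bounds are clear. For the third, let $e_j=\int_\HH|(\Delta-\lambda)(\vartheta\psi_j)|^2$, so that $\sum_je_j=O(n)$. The integral over $\cN$ is at most a constant times the sum of $e_j$ over all $j$ within distance $2r_0$ of $\mathcal D$. Given $(\phi,\psi)$, each point lies in $\mathcal D$ with probability at most $2\tau+2\delta$, and the bound follows.

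The function $E(r)=\frac1{2\pi}\mathrm{Re}\,Q_{-1/2+\ii\rho}(\cosh r)$, where $Q$ is the Legendre function, is a radial fundamental solution of $\Delta-\lambda$. It has a logarithmic singularity at $0$, and $E,E'=O(e^{-r/2})$ for $r\ge1$. Fix a smooth $\chi$ which equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$, and put $\g(r)=\chi(\delta r)E(r)$. Then $(\Delta-\lambda)\g$ is the Dirac mass minus a smooth radial function $\p$. Both $\g$ and $\p$ vanish for $r>1/\delta$, and
\begin{equation}\label{eq:gp}
|\g(r)|=O\big((1+\log_+\tfrac1r)\,e^{-r/2}\big),\qquad|\p(r)|=O(\delta e^{-r/2}).
\end{equation}
Viewing them as integral operators on $X_{\phi'}$, we have $\widetilde\psi=\g q+\p\widetilde\psi$.

Let $t\ge1$, and let $\zeta_1,\zeta_2$ be independent real white noises on $X_{\phi'}$. The \textbf{\emph{message}} is
\[
\cM=(\cM_1,\cM_2)=\Big(\mathbf 1_\cN\cdot(q+\sqrt t\,\zeta_1),\ \ \widetilde\psi+\sqrt{t/\delta}\;\zeta_2\Big).
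\]
Shifting a white noise by $f$ gives a law of relative entropy $\frac12\int f^2$. Mutual information is at most the mean relative entropy with respect to any fixed reference law, so by \eqref{eq:energy},
\begin{equation}\label{eq:cost}
\Inf(\phi;\cM\mid\cC,\phi')\le\frac1{2t}\,\E\left[\int_\cN q^2+\delta\int\widetilde\psi^2\right]\le\frac{C_0\,\delta n}{t},
\end{equation}
where $C_0$ depends only on $\Sigma$ and $\lambda$. From $(\cC,\phi',\cM)$ one can compute the field
\begin{equation}\label{eq:Z}
Z\eqdf\g\cM_1+\p\cM_2=\widetilde\psi+\sqrt t\,W-\g(\mathbf 1_{\cN^c}q),\qquad W\eqdf\g(\mathbf 1_\cN\zeta_1)+\delta^{-1/2}\,\p\zeta_2 .
\end{equation}
It is defined at every point, since $\g$ and $\p$ are square integrable. By \eqref{eq:energy} and Cauchy--Schwarz, the term $\g(\mathbf 1_{\cN^c}q)$ at a point $[x,j]$, with $x$ fixed and $j$ uniform, tends to $0$ in probability.

\subsection{The view from one side of a cut}

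Let $\gamma_0\in\{1,a\}$. Choose $j\in[n]$ uniformly, and let $\PP_{\gamma_0}$ denote probability conditioned on $j\in\gamma_0S$. This event is determined by $(\cC,j)$. It has probability exactly $\delta$ given $(\phi,\psi,T,j)$, so the conditioning does not change the law of the latter. In particular, under $\PP_{\gamma_0}$ the law of $\psi_j$ converges to $\mu$, and Lemma \ref{lem:local} still holds. We always include $\gamma_0^{-1}$ in $\cF$. On the event in that lemma, call a coset $\langle b\rangle\gamma$ with $\gamma\in\cF$ \emph{selected} if $\gamma j\in S$. The coset $\langle b\rangle\gamma_0^{-1}$ is then selected, and the others are selected independently with probability $\delta$. We associate to $\langle b\rangle\gamma$ the geodesic $\gamma^{-1}\mathfrak l_0$, where $\mathfrak l_0$ is the axis of $b$.

\begin{lem}\label{lem:agree}
There is a half-plane $A$ such that for every finite $\cX\subset A$ we have $\widetilde\psi_j|_\cX=\psi_j|_\cX$ with $\PP_{\gamma_0}$-probability $1-O_\cX(\delta)-o_*(1)$.
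\end{lem}

\begin{proof}
Consider the Cayley graph with edges $(\gamma,s\gamma)$ for generators $s$, mapped to $\HH$ by $\gamma\mapsto\gamma^{-1}o$. Call the $a$-edges leaving $\langle b\rangle\cup\langle b\rangle a^{-1}$ \emph{forbidden}. They lie within bounded distance of $\mathfrak l_0\cup a\mathfrak l_0$. Let $s$ be a generator other than $a,b$. It commutes with neither $b$ nor $aba^{-1}$, so its attracting fixed point is not an endpoint of these two geodesics. Let $A$ be a half-plane around this fixed point which is very far from both.

Suppose $x\in A$ and $\gamma x\in\mathrm{supp}\,\vartheta$. Then $1$ is joined to $\gamma$ by a path without forbidden edges: follow the powers of $s$ until their images enter $A$, and then shadow a geodesic segment in $A$ ending at $x$. For $x\in\cX$ we need finitely many such paths. Let $\cF$ contain their vertices. With the stated probability, these paths, traced from $j$, use no hidden edge. Then $\phi'(\gamma)j=\phi(\gamma)j$ for all relevant $\gamma$ in \eqref{eq:transplant}.
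\end{proof}

Given everything except the white noises, $W_j|_\cX$ is a centered Gaussian vector. Its covariance $C$ depends only on $(\cC,\phi',j)$.

\begin{lem}\label{lem:noise}
There is $K_0=K_0(\Sigma,\lambda)$ with the following property. For every finite $\cX\subset\HH$, every $\delta$ and $\gamma_0$, there is a deterministic $K_0$-bounded matrix $\overline C$, independent of $\tau$ and $n$, such that with $\PP_{\gamma_0}$-probability $1-O_\cX(\delta)-o_*(1)$, the matrix $C$ is $K_0$-bounded and $C\preceq\overline C$.
\end{lem}

\begin{proof}
As $(\phi',\cC)$ and $(\phi,\cC)$ have the same law, we may apply Lemma \ref{lem:local} to $\phi'$, with $\cF$ large in terms of $\cX$ and $\delta$. On its event, the map $z\mapsto[z,j]$ is injective on the $1/\delta$-neighborhood of $\cX$. Moreover, within this neighborhood the preimage $\widetilde\cN$ of $\cN$ is covered by the strips $\mathfrak l^+$ of a fixed width about the geodesics $\mathfrak l$ of the selected cosets. Writing $\g_x=\g(d(x,\cdot))$ and similarly for $\p$, we get
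\[
C(x,x')=\int_{\widetilde\cN}\g_x\g_{x'}+\frac1\delta\int_\HH\p_x\p_{x'},\qquad C\preceq C'\eqdf\Big(\sum_{\mathfrak l\text{ selected}}\int_{\mathfrak l^+}\g_x\g_{x'}+\frac1\delta\int_\HH\p_x\p_{x'}\Big)_{x,x'} .
\]
Let $\Lambda_{\mathfrak l}(x,x')=\int_{\mathfrak l^+}|\g_x\g_{x'}|$ and $d=d(x,x')$. If $z$ is at distance $h$ from the segment $[x,x']$, then $d(x,z)+d(x',z)\ge d+2h-O(1)$. The points within distance $h+1$ of the segment have area $O((1+d)e^h)$, and those of them in a given strip have area $O(1+d+h)$. Sum over integers $h\le1/\delta$ using \eqref{eq:gp}; the logarithmic singularities are handled by Cauchy--Schwarz on unit discs. As the strips have bounded overlap, we find that
\[
\Lambda_{\mathfrak l}(x,x'),\qquad\delta\sum_{\mathfrak l}\Lambda_{\mathfrak l}(x,x'),\qquad\frac1\delta\int_\HH|\p_x\p_{x'}|
\]
are all $O(\Xi(d))$, uniformly in $\delta$.

The same computation gives $\Lambda_{\mathfrak l}(x,x)=O((1+r)e^{-r})$ with $r=d(x,\mathfrak l)$. There are $O(e^r)$ geodesics $\mathfrak l$ within distance $r$ of $x$, and $\Lambda_{\mathfrak l}(x,x')^2\le\Lambda_{\mathfrak l}(x,x)\Lambda_{\mathfrak l}(x',x')$. Hence $\sum_{\mathfrak l}\Lambda_{\mathfrak l}(x,x')^2=O(1)$.

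It follows that over the random selection, both $C'(x,x')$ and $\sum_{\mathfrak l\text{ selected}}\Lambda_{\mathfrak l}(x,x')$ have mean $O(\Xi(d))$ and variance $O(\delta)$. By Chebyshev's inequality, with probability $1-O_\cX(\delta)$ they all differ from their means by at most $\min(\Xi(d),1/|\cX|)$. In this case $|C(x,x')|=O(\Xi(d))$ and $C\preceq C'\preceq\overline C\eqdf\E C'+\mathrm{Id}$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:typical}]
By Lemma \ref{lem:typ-temp} and Proposition \ref{prop:cov}, it is enough to show that $\mu$ is Gaussian. Assume it is not, and let $y$ be given by Proposition \ref{prop:filter}. It is non-constant, so there is $s\in\R$ with $\mu(y=s)=0$ and $p\eqdf\mu(y>s)\in(0,1)$. Put $\alpha=\h(p)/5$. We choose the parameters in the following order: $t$ and $\varepsilon$, then the filters, then $\delta$, then $\tau$.

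Fix $t\ge1$ and $0<\varepsilon<\frac1{18}$ such that
\begin{equation}\label{eq:choice}
C_0/t+2\h(9\varepsilon)\le\alpha/2,
\end{equation}
and such that $[p-3\varepsilon,p+3\varepsilon]\subset(0,1)$ and $\h>\h(p)/2$ on this interval. Choose $\varepsilon_1>0$ with $\mu(|y-s|\le4\varepsilon_1)\le\varepsilon$, and put $\varepsilon_2=\varepsilon_1\sqrt\varepsilon$. Take a bounded continuous real $F_0$ with $\|F_0-y\|_{L^2(\mu)}\le\varepsilon_2$, and define a labeling by
\[
\xi(j)=\mathbf 1\{F_0(\psi_j)>s\}.
\]
For large $n$, the proportion of ones is within $3\varepsilon$ of $p$. The law of $\xi$ is invariant under permutations of $[n]$, so $\Ent(\xi)\ge\h(p)n/2$. By Lemma \ref{lem:handles}, after passing to a subsequence we may choose the pair $(a,b)$ so that $\Ent(\xi\mid b)\ge\alpha n$.

For each $\gamma_0\in\{1,a\}$, apply Proposition \ref{prop:filter} with the half-plane of Lemma \ref{lem:agree}, with $K=tK_0$ and with accuracy $\varepsilon_2$. This gives $\cX$, $F$ and the functions $F_C$, none of which depends on $\delta$. For $j\in\gamma_0S$, we guess the label
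\[
\xi(\gamma_0^{-1}j)=\mathbf 1\{(\pi(\gamma_0)F_0)(\psi_j)>s\}
\]
to be $\mathbf 1\{F_{tC}(Z_j|_\cX)>s\}$, and guess arbitrarily if $C$ is not $K_0$-bounded. The guess is a function of $(\cC,\phi',\cM)$.

We bound its error under $\PP_{\gamma_0}$. Let $\Theta$ correspond to the matrix $t\overline C$ of Lemma \ref{lem:noise}. It is bounded and continuous, so the mean of $\Theta(\psi_j)$ is at most $\varepsilon_2^2+o(1)$. By Chebyshev's inequality, the probability that the conclusion of Lemma \ref{lem:noise} holds and yet $|F_{tC}((\psi_j+\sqrt t\,W_j)|_\cX)-F(\psi_j)|\ge\varepsilon_1/2$ is at most $4\varepsilon+o(1)$. By \eqref{eq:Z}, Lemma \ref{lem:agree} and the Lipschitz property, it follows that
\[
\PP_{\gamma_0}\big(C\text{ is $K_0$-bounded and }|F_{tC}(Z_j|_\cX)-F(\psi_j)|<\varepsilon_1\big)\ge1-4\varepsilon-O_\cX(\delta)-o_*(1).
\]
On this event the guess is correct, unless $\psi_j$ lies in the closed set
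\[
\{|\pi(\gamma_0)F_0-s|\le3\varepsilon_1\}\ \cup\ \{|F-\pi(\gamma_0)F_0|\ge2\varepsilon_1\},
\]
whose $\mu$-measure is at most $3\varepsilon$. Now fix $\delta$ so small that both terms $O_\cX(\delta)$ are less than $\varepsilon$. For small $\tau$ and large $n$, the guess is then wrong with $\PP_{\gamma_0}$-probability at most $9\varepsilon$.

The guesses for $\gamma_0=1$ concern $\xi^-$, and those for $\gamma_0=a$ concern $\xi^+$. Since $\E|S|=\delta n$, subadditivity of entropy and concavity of $\h$ give
\[
\Ent(\xi^-,\xi^+\mid\cC,\phi',\cM)\le2\h(9\varepsilon)\,\delta n .
\]
Given $\cC$, the homomorphism $\phi'$ is independent of $(\phi,\psi)$. So by Proposition \ref{prop:gain}, \eqref{eq:cost} and \eqref{eq:choice},
\begin{align*}
\alpha\delta n-o_*(n)&\le\Inf(\phi;\xi^-,\xi^+\mid\cC)=\Inf(\phi;\xi^-,\xi^+\mid\cC,\phi')\\
&\le\Inf(\phi;\cM\mid\cC,\phi')+\Ent(\xi^-,\xi^+\mid\cC,\phi',\cM)\le\alpha\delta n/2 .
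\end{align*}
For small $\tau$ and large $n$ this is a contradiction.
\end{proof}

\section{Epilogue}

By Corollary \ref{cor:main}, the full form of Berry's prediction for random coverings, with variance one, would now follow from a uniform bound on $\|\psi\|_p$ for a single $p>2$. Remark \ref{rem:sigma} shows that a proof of such a bound has to distinguish true eigenfunctions from approximate ones, which our argument never does. We also leave open the bottom of the spectrum, $\lambda=\frac14$, where the two frequencies $\pm\rho$ in Lemma \ref{lem:halfplane} merge. Finally, it would be interesting to find a substitute for Section \ref{sec:cut} in the Weil--Petersson model.

\end{document}
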